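\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\DR}{\mathsf{DR}}
\newcommand{\td}{\mathrm{td}}
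\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The intrinsic rings of the universal compactified Jacobian]{The intrinsic Chow and cohomology rings of the universal compactified Jacobian via the double ramification cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the intrinsic cohomology ring of the universal compactified Jacobian, introduced by Bae, Maulik, Shen, and Yin, and we lift it to the Chow ring. For every fine compactified Jacobian over $\Mbar_{g,n}$, the perverse filtration equals a Chern filtration which is already defined on Chow groups. In both theories, the associated graded ring is the quotient of a ring built from the spaces $\Mbar_{g,n+k}$ by the annihilator of a single coefficient of the double ramification cycle. It is therefore independent of the degree and of the compactification. This includes the case $n=0$ and the compactifications not given by a polarization. We also show that the intrinsic tautological ring is well defined and has the same presentation.

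The main ingredient is a decomposition of the relative diagonal which has degree at most $2g$ in the Chern classes of the universal line bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
All varieties and stacks are complex, and Chow and cohomology groups have $\BQ$-coefficients. We fix $g\geq 1$ and $n\geq 0$ with
\[
r:=2g-2+n>0.
\]

The universal Jacobian has many modular compactifications over $\Mbar_{g,n}$. Bae, Maulik, Shen, and Yin \cite{BMSY} found that their cohomology rings differ in general, but become isomorphic on passing to the associated graded for the perverse filtration. They call the result the \emph{intrinsic cohomology ring}. Their theorem compares two compactifications with each other and does not identify the common ring.

In this paper we give a presentation of this ring in which no Jacobian appears; see Theorem~\ref{thm:main}. The presentation holds for all $n$ and all fine compactified Jacobians. It also holds for Chow rings and for tautological rings.

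\subsection{Fine compactified Jacobians}
Let $B\subset\Mbar_{g,n}$ be a nonempty open substack, the main case being $B=\Mbar_{g,n}$. Consider the $\BG_m$-rigidified stack of simple rank $1$ torsion-free sheaves of degree $d$ on the curves of $B$. A \emph{fine compactified Jacobian}
\[
\pi\colon J\to B
\]
is a nonempty open substack which is proper over $B$. Those defined by the nondegenerate polarizations of Kass--Pagani \cite{KP} and Melo \cite{Me} are called \emph{classical}. Classical ones exist for all $(g,n)$, for instance with $d=g$. Non-classical ones exist over $\Mbar_{g,n}$ as soon as $n\geq1$ and $2g+n\geq 8$, by a result of Fava; see \cite{FPV2}. We denote by $P_\bullet H^*(J)$ the perverse filtration of $\pi$, indexed from $0$ to $2g$.

\begin{thm}[{\cite[Theorem 0.6]{BMSY}}]\label{thm:BMSY}
Let $n\geq 1$, and let $J$ be a classical fine compactified Jacobian over $\Mbar_{g,n}$. The cup-product makes $\Gr^P_\bullet H^*(J)$ a bigraded $H^*(\Mbar_{g,n})$-algebra, whose isomorphism class does not depend on $J$.
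\end{thm}

The following were left open in \cite{BMSY}: the case $n=0$ (Remark~0.7), non-classical compactifications (Section~0.6.1), a version for Chow rings (Remarks~1.7 and~2.7), and the invariance and structure of the tautological subring (Question~0.10). We treat all four.

\subsection{A ring built from moduli spaces of curves}\label{sec:ring}
Let $\sA^*(-)$ stand for either $\Chow^*(-)$ or $H^*(-)$. Let $B_k\subset\Mbar_{g,n+k}$ be the preimage of $B$. We call the original markings $x_1,\dots,x_n$ and the new ones $y_1,\dots,y_k$. The two complementary forgetful maps $\pr_1\colon B_{k+l}\to B_k$ and $\pr_2\colon B_{k+l}\to B_l$ define an associative product
\[
\sA^*(B_k)\otimes\sA^*(B_l)\to\sA^*(B_{k+l}),\qquad \alpha\star\beta:=\pr_1^*\alpha\cdot\pr_2^*\beta .
\]

We write $\omega$ for the line bundle $\omega_{B_1/B}(x_1+\dots+x_n)$ on the universal curve $B_1\to B$, and also for its pullbacks. It has degree $r$. For $a\in\BZ^m$ with $\sum a_i=br$, $b\in\BZ$, let
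\[
\DR(a)\in\Chow^g(B_m)
\]
be the twisted double ramification cycle for the condition $\CO(\sum a_iy_i)\simeq\omega^{\otimes b}$. It is given by Pixton's formula \cite{BHPSS} with twist $b$ and vector $(0,\dots,0,a_1+b,\dots,a_m+b)$. It is a polynomial in $a$ by work of Pixton and Spelier; this also follows from \eqref{eq:RR} below. We use only one of its coefficients:
\[
\sW:=\text{the coefficient of } a_1a_2\cdots a_{2g} \text{ in } \DR(a)\in\Chow^g(B_{2g}).
\]
This is an explicit tautological class, symmetric in $y_1,\dots,y_{2g}$. For $0\leq k\leq 2g$ it defines an operator
\[
\sW_k\colon\sA^*(B_k)\to\sA^*(B_{2g-k}),\qquad \alpha\mapsto\pr_{2*}(\sW\cdot\pr_1^*\alpha).
\]
We set $\sW_k=0$ for $k>2g$. By the projection formula, $\bigoplus_k\ker\sW_k$ is an ideal for $\star$.

\begin{defn}
The \emph{intrinsic ring} is the bigraded $\sA^*(B)$-algebra
\[
\mathbb{A}_B:=\bigoplus_{k=0}^{2g}\ \sA^*(B_k)\big/\ker\sW_k
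\]
with the product $\star$. Classes from $\sA^m(B_k)$ have bidegree $(k,m)$.
\end{defn}

When $B=\Mbar_{g,n}$, Poincar\'e duality shows that $\alpha\in H^*(\Mbar_{g,n+k})$ vanishes in this ring if and only if
\[
\int_{\Mbar_{g,n+2g}}\sW\cdot(\alpha\star\beta)=0\qquad\text{for all }\beta\in H^*(\Mbar_{g,n+2g-k}).
\]

\subsection{Main results}\label{sec:results}
A fine compactified Jacobian $J$ carries a universal quasistable curve $p\colon J_1\to J$. On it there is a universal line bundle $L$, defined locally on $J$ and up to line bundles from $J$. The line bundle $L^{\otimes r}\otimes p^*\langle L,\omega\rangle^{-1}$, where $\langle-,-\rangle$ is the Deligne pairing, is canonical. We set
\[
\xi:=\tfrac1r\,c_1\big(L^{\otimes r}\otimes p^*\langle L,\omega\rangle^{-1}\big)\in\Chow^1(J_1).
\]
Adding $k$ markings to the quasistable curve gives a diagram
\[
B_k\xleftarrow{\ q_k\ }J_k\xrightarrow{\ p_k\ }J ;
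\]
see Section~\ref{sec:tower}. Let $\xi_i\in\Chow^1(J_k)$ be the pullback of $\xi$ by the marking $y_i$. We define
\[
\Phi_k\colon\sA^*(B_k)\to\sA^*(J),\qquad \Phi_k(\alpha):=p_{k*}(\xi_1\cdots\xi_k\cdot q_k^*\alpha),
\]
and the \emph{Chern filtration}
\[
\sC_k\sA^*(J):=\im\Phi_0+\dots+\im\Phi_k .
\]

\begin{thm}\label{thm:main}
Let $n\geq0$, and let $J$ be any fine compactified Jacobian over $B$, of any degree. For $\sA^*=\Chow^*$ and for $\sA^*=H^*$, we have the following.
\begin{enumerate}
\item[(i)] The Chern filtration is multiplicative, and $\sC_{2g}\sA^*(J)=\sA^*(J)$.
\item[(ii)] The maps $\Phi_k$ induce an isomorphism of bigraded $\sA^*(B)$-algebras
\[
\mathbb{A}_B\xrightarrow{\ \simeq\ }\Gr^{\sC}_\bullet\sA^*(J).
\]
\item[(iii)] In cohomology, $\sC_kH^*(J)=P_kH^*(J)$ for all $k$.
\end{enumerate}
\end{thm}

The left-hand side of (ii) does not involve $J$. We obtain the following extension of Theorem~\ref{thm:BMSY}.

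\begin{thm}\label{thm:indep}
For any two fine compactified Jacobians $J,J'$ over $B$, there are canonical isomorphisms
\[
\Gr^{\sC}_\bullet\Chow^*(J)\simeq\Gr^{\sC}_\bullet\Chow^*(J'),\qquad
\Gr^P_\bullet H^*(J)\simeq\Gr^P_\bullet H^*(J')
\]
of bigraded algebras over $\Chow^*(B)$ and $H^*(B)$ respectively. Both are induced by an isomorphism $h(J/B)\simeq h(J'/B)$ of relative Chow motives. In the setting of Theorem~\ref{thm:BMSY}, the second one is the isomorphism constructed in \cite{BMSY}.
\end{thm}

Taking for $B$ the locus of integral curves in $\Mbar_g$, where every degree is allowed, we also get a Chow-theoretic version of \cite[Theorem~0.3]{BMSY}.

Finally, let $R^*(J)\subset\sA^*(J)$ be the tautological ring, recalled in Section~\ref{sec:taut}, with the induced filtration. The next result answers \cite[Question~0.10]{BMSY}.

\begin{thm}\label{thm:taut}
Let $B=\Mbar_{g,n}$. Both in Chow and in cohomology, the isomorphism of Theorem~\ref{thm:main}(ii) restricts to an isomorphism
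\[
\bigoplus_{k=0}^{2g}\ R^*(\Mbar_{g,n+k})\big/\big(R^*(\Mbar_{g,n+k})\cap\ker\sW_k\big)\xrightarrow{\ \simeq\ }\Gr^{\sC}_\bullet R^*(J).
\]
In particular, the isomorphisms of Theorem~\ref{thm:indep} respect the tautological subrings.
\end{thm}

\subsection{Ideas of the proofs}
The proof of Theorem~\ref{thm:BMSY} applies a Fourier--Mukai equivalence to a fixed fine compactified Jacobian of degree $0$. We use no such equivalence. Instead we bound the Chern filtration from two sides.

On one side, the pushforward of $\xi_1\cdots\xi_m$ to $B_m$ vanishes for $m<2g$, and equals $(-1)^g\sW$ for $m=2g$ (Proposition~\ref{prop:push}). On the other side, the relative diagonal of $J$ can be written with at most $2g$ factors $\xi$, counting both copies of $J$ (Theorem~\ref{thm:diag}). Since the two bounds match, the Chern filtration is its own orthogonal, and the pairing on its graded pieces is given by $\sW$. This yields the presentation.

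The second bound is the main point. We express the diagonal through the $g$-th Chern class of an index bundle and apply Grothendieck--Riemann--Roch. The Todd class which appears involves the nodes of a semistable curve, so it is not pulled back from $B_1$. We rewrite it, with a controlled number of factors $\xi$, by using the order statistics of points on an edge of a tropical curve (Proposition~\ref{prop:todd}).

\subsection{Relations to other work and further discussions}

\subsubsection{Independence results}
The cohomology groups of fine compactified Jacobians are known to be independent of the compactification; see Migliorini--Shende--Viviani \cite{MSV}, Pandharipande--Petersen--Schmitt--Wood \cite{PPSW}, and Fava--Pagani--Viviani \cite{FPV2}. The last paper also treats the $H^*(\Mbar_{g,n})$-module structure and derived categories. Wu \cite{Wu} treats intersection cohomology for degenerate polarizations. The conjecture of \cite{BMSY} on the ring structure for a single curve is addressed in \cite{DQ}.

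\subsubsection{Abel--Jacobi theory}
For classical $J$ and $n\geq1$, the pushforward formula of Proposition~\ref{prop:push} is due to Bae--Molcho--Pixton \cite[Theorem~1.1]{BMP}. We prove it for all $J$ by the vanishing argument of Mumford and Arinkin \cite{Ar}; compare \cite{MRV}. The modification of $J\times_BJ$ used in Section~\ref{sec:diag} is modeled on the one in \cite{BMP}, where pushforwards of tautological classes are also studied. That the unit section is tautological follows from \cite{BHPSS}.

Bae--Feusi--Iribar L\'opez--Molcho \cite{BFIM} construct a multiplicative weight filtration on Chow groups for degenerations of abelian varieties of torus rank at most one. They mention forthcoming work on such a filtration for fine compactified Jacobians.

\subsubsection{Chern filtrations}
Obtaining generators from a Chern class formula for the diagonal is a method of Ellingsrud--Str\o mme \cite{ES} and Beauville \cite{Be}. Identities of the form ``perverse $=$ Chern'' come from the study of Higgs bundles and one-dimensional sheaves \cite{MS,KPS}. Our passage from semi-orthogonal projectors to perverse truncations follows Maulik--Shen--Yin \cite{MSY}. We do not compare $\sC_\bullet\Chow^*(J)$ with the filtration cut out by their Fourier projectors, and we consider only nodal curves. Degenerate stability conditions are discussed in Remark~\ref{rmk:IH}.

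\section{The Chern filtration}

In this section we collect the facts about $J$ that we need, and the formal properties of the maps $\Phi_k$. Our stacks are quotients of algebraic spaces by linear groups. Chow groups, Riemann--Roch \cite{EG}, and relative correspondences with their sheaf-theoretic realizations \cite{CH} are taken equivariantly. We write $\FM_{g,n}$ for the stack of prestable curves.

\subsection{Stability}
Set $\chi=d+1-g$. For a sheaf $F$ on a curve and a subcurve $Y$, let $F_Y$ be the torsion-free quotient of $F|_Y$. Let $F^Y=\ker(F\to F_{Y^c})$ be the largest subsheaf supported on $Y$. We use the following known facts.

\begin{enumerate}
\item[(F1)] The stack $J$ is nonsingular and irreducible, and $\pi$ is representable and flat of relative dimension $g$. By \cite{EP}, $J$ parameterizes quasistable curves $C'$ with a line bundle $L$ of degree $1$ on each unstable component. The sheaf $F$ is the pushforward of $L$ to the stable model, and $L$ is a quotient of the pullback of $F$. The resulting map $J\to\FM_{g,n}$ is smooth.
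\item[(F2)] Let $b\in B$. By \cite{Vi,FPV1} (see also \cite[Theorem A]{FPV2}), there are integers $s_Y$, indexed by the subcurves $Y\subset C_b$ with $Y$ and $Y^c$ nonempty and connected, such that $s_Y+s_{Y^c}=\chi+1$ and
\[
J_b=\{F:\chi(F)=\chi,\ \chi(F_Y)\geq s_Y\text{ for all }Y\}.
\]
In particular, membership in $J_b$ depends only on the quasistable model $C'\to C_b$ and the multidegree of $L$.
\end{enumerate}

\begin{lem}\label{lem:hom}
If $F,F'\in J_b$, then every nonzero map $F\to F'$ is an isomorphism.
\end{lem}

\begin{proof}
If the map is generically nonzero on every component, it is injective. It is then an isomorphism because $\chi(F)=\chi(F')$.

Otherwise, let $Y\neq C_b$ be a connected component of the support of its image. Then $F_Y$ injects into $F'^{\,Y}$ with cokernel of finite length, so $\chi(F_Y)\leq\chi(F'^{\,Y})$. Let $Z_1,\dots,Z_t$ be the connected components of $Y^c$. Each $Z_i^c$ is connected, so (F2) gives $\chi(F^{Z_i})\leq\chi-s_{Z_i^c}=s_{Z_i}-1$. Hence
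\[
\chi(F_Y)=\chi-\sum_i\chi(F^{Z_i})>\chi-\sum_is_{Z_i}\geq\chi-\sum_i\chi(F'_{Z_i})=\chi(F'^{\,Y}),
\]
a contradiction.
\end{proof}

\subsection{Adding markings}\label{sec:tower}
We call a marked prestable curve \emph{semistable} if each unstable component is an unmarked rational curve with two nodes. Let $\CC\to S$ be a family of $n$-marked semistable curves with stable models in $B$. Set $S_0=S$ and $S_1=\CC$. Inductively, let $S_{k+1}\to S_k$ be the $(n+k)$-marked curve obtained by Knudsen's construction from $S_k\times_{S_{k-1}}S_k$ and its diagonal section.

Thus $S_k$ parameterizes a point $s\in S$ and an $(n+k)$-marked curve with a contraction onto $\CC_s$, all contracted components being stable. The construction commutes with base change and is symmetric in $y_1,\dots,y_k$. The forgetful maps, in particular $p_k\colon S_k\to S$, are flat and proper. Stabilization gives $q_k\colon S_k\to B_k$.

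The curve $S_{k+1}\to S_k$ is semistable, with stable model $S_k\times_{B_k}B_{k+1}$. In particular, the divisor of each section $y_i$ in $S_{k+1}$ is pulled back from $B_{k+1}$. Suppose that $S$ is integral and the general curve is nonsingular. Then
\begin{equation}\label{eq:bir}
S_{j+k+l}\to S_{j+k}\times_{S_j}S_{j+l},\qquad S_{k+1}\to S_k\times_{B_k}B_{k+1}
\end{equation}
are proper birational maps of integral stacks. Indeed, all these stacks are flat over $S$, so it suffices to look at the generic fiber.

\begin{lem}\label{lem:Jk}
The map $q_k\colon J_k\to B_k$ is a fine compactified Jacobian. Its universal quasistable curve is $J_{k+1}$, with the pullback of $L$.
\end{lem}

\begin{proof}
By induction we may take $k=1$; compare \cite[Theorem D]{FPV2}. Let $\widehat C\to C'$ be a point of $J_1$. Then $\widehat C$ is quasistable, and the pullback $\widehat L$ of $L$ has degree $1$ on its unstable components. We recover $(C',L)$ by forgetting $y_1$ and contracting its component if that component becomes unstable and has degree $0$. So $J_1$ maps injectively, with the same automorphism groups, to the nonsingular stack of simple sheaves over $B_1$. The map is birational, hence an open immersion by Zariski's main theorem. Finally $J_1$ is proper over $B$, hence over $B_1$.
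\end{proof}

\subsection{Correspondences}
We regard $\Phi_k$ as the relative correspondence
\[
(q_k,p_k)_*(\xi_1\cdots\xi_k)\in\Chow_*(B_k\times_BJ),
\]
and we denote its transpose by $\Psi_k$. Thus $\Psi_k(z)=q_{k*}(\xi_1\cdots\xi_k\cdot p_k^*z)$. A class on $B_{k+l}$ is regarded as a correspondence between $B_k$ and $B_l$ by pushing it forward to $B_k\times_BB_l$. Set
\[
w_m:=q_{m*}(\xi_1\cdots\xi_m)\in\Chow^{m-g}(B_m).
\]

\begin{lem}\label{lem:formal}
We have $\Phi_k(\alpha)\cdot\Phi_l(\beta)=\Phi_{k+l}(\alpha\star\beta)$. Moreover, the correspondence $\Psi_l\circ\Phi_k$ from $B_k$ to $B_l$ is the one given by $w_{k+l}$.
\end{lem}

\begin{proof}
As $p_k$ is flat and proper, both the product and the composition are computed on $J_k\times_JJ_l$. By \eqref{eq:bir} we may replace this stack by $J_{k+l}$, where the two monomials in the $\xi_i$ multiply to $\xi_1\cdots\xi_{k+l}$.
\end{proof}

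\section{Pushforwards and the double ramification cycle}

The goal of this section is the first of our two bounds.

\begin{prop}\label{prop:push}
For every fine compactified Jacobian, $w_m=0$ if $m<2g$, and $w_{2g}=(-1)^g\sW$.
\end{prop}

\begin{proof}
Clearly $w_0=0$, so let $m\geq1$. Let $G\to B_m$ be the semi-abelian scheme of line bundles of multidegree $0$, with zero section $e$. Let $M$ be its universal line bundle, trivialized along $y_1$. By (F2) and Lemma~\ref{lem:Jk}, $G$ acts on $J_m$.

For $a\in\BZ^m$ with $\sum a_i=br$, set $M_a=\CO(\sum a_iy_i)\otimes\omega^{\otimes -b}$. Let $Z_a\subset G$ be the closure of the locus where the curve is nonsingular and $M\otimes M_a$ is trivial. Tensoring by $M_a$ embeds $G$ as an open subspace of the relative Picard space. By \cite{BHPSS}, the double ramification cycle is the pullback of the closure of the trivial section of the relative Picard space. Hence
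\[
\DR(a)=e^*[Z_a].
\]

Consider the line bundle $\CP_a=\langle M\otimes M_a,L\rangle$ on $G\times_{B_m}J_m$. It does not depend on the normalization of $L$, because $M\otimes M_a$ has total degree $0$. Its first Chern class restricts to $\sum a_i\xi_i$ over $e$. Let $K_a$ be its derived pushforward to $G$, which is a perfect complex since $q_m$ is flat and proper. We claim that $K_a$ is supported in codimension $\geq g$, and that its codimension $g$ cycle is $(-1)^g[Z_a]$.

\smallskip\noindent\emph{Irreducible curves.}
Over the open locus of irreducible curves, the marking $y_1$ identifies $J_m$ with the degree $0$ compactified Jacobian. Up to an automorphism of $G$ and a line bundle on $G$, the bundle $\CP_a$ becomes the Poincar\'e bundle. By Arinkin's theorem \cite{Ar}, for a family of integral locally planar curves, the pushforward of the Poincar\'e bundle to the Jacobian is a line bundle on the zero section, placed in degree $g$. This proves the claim over this locus.

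\smallskip\noindent\emph{Reducible curves.}
Let $s\in B_m$ have dual graph $\Gamma$, and let $M_1\in G_s$ lie in the support of $K_a$. Set $M'=M_1\otimes M_a$. Then the line bundle $\langle M',L\rangle$ on the fiber $J_{m,s}$ has nonzero cohomology.

By bilinearity of the Deligne pairing, the $\BG_m$-torsor $N\mapsto\langle M',N\rangle^\times$ over $G_s$ is a commutative algebraic group. It acts on $\langle M',L\rangle$ compatibly with the action of $G_s$ on $J_{m,s}$, and $\BG_m$ acts by scalars. A common eigenvector in the cohomology gives a character which trivializes the torsor. So if $M_2\in G_s$ is a second point of the support, the line bundle $\langle M_1\otimes M_2^{-1},-\rangle$ is trivial on $G_s$.

Let $A_s$ be the abelian quotient of $G_s$, that is, the Jacobian of the normalization of the curve. The last line bundle is pulled back from the point of $\Pic^0(A_s)\simeq A_s$ given by the image of $M_1\otimes M_2^{-1}$. The kernel of $\Pic(A_s)\to\Pic(G_s)$ is a quotient of the character lattice of the torus of $G_s$, hence is countable. So the image in $A_s$ of the support is constructible and countable, and therefore finite. The support thus meets $G_s$ in dimension at most $h^1(\Gamma)$. Over the stratum of $\Gamma$, its codimension in $G$ is at least
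\[
|E(\Gamma)|+g-h^1(\Gamma)=g+|V(\Gamma)|-1 .
\]
This exceeds $g$ for reducible curves, which proves the claim.

\smallskip
Now apply Riemann--Roch \cite{EG} to $G\times_{B_m}J_m\to G$ and pull back by $e$. We obtain
\begin{equation}\label{eq:RR}
q_{m*}\Big(\exp\big(\textstyle\sum_ia_i\xi_i\big)\cdot t\Big)=(-1)^g\DR(a)+(\text{terms of codimension}>g).
\end{equation}
Here $t$ is the restriction of the Todd class of $G\times_{B_m}J_m$. It has constant term $1$ and is independent of $a$. In each codimension the left-hand side is a polynomial in $a$, and the allowed vectors $a$ are Zariski dense. The coefficient of $a_1\cdots a_m$ in codimension $m-g$ is $w_m$. Both statements follow.
\end{proof}

Together with Lemma~\ref{lem:formal}, this gives identities of relative correspondences
\begin{equation}\label{eq:orth}
\Psi_l\circ\Phi_k=0\quad(k+l<2g),\qquad \Psi_{2g-k}\circ\Phi_k=(-1)^g\,\sW_k .
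\end{equation}

\section{Decomposition of the diagonal}\label{sec:diag}

In this section we prove the second bound. We write $R^*(B_k)$ for the image of the tautological ring of $\Mbar_{g,n+k}$.

\begin{thm}\label{thm:diag}
There are classes $\gamma_{k,l}\in R^g(B_{k+l})\subset\Chow^g(B_{k+l})$, for $k+l\leq 2g$, which are independent of $J$ and $d$, such that for every fine compactified Jacobian
\[
[\Delta_{J/B}]=\sum_{k+l\leq 2g}\Phi_k\circ\gamma_{k,l}\circ\Psi_l\ \in\Chow_*(J\times_BJ).
\]
\end{thm}

\subsection{The diagonal as a Chern class}
Let $\FX$ be the stack of semistable curves with stable model in $B$, equipped with two line bundles $L,L'$ and with trivializations of $\langle L,\omega\rangle$ and $\langle L',\omega\rangle$, subject to the following open conditions.
\begin{enumerate}
\item[(a)] On each maximal chain of unstable components, each of $L,L'$ has nonnegative degrees with sum at most $1$.
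\item[(b)] $L\otimes L'$ has positive degree on each unstable component.
\item[(c)] The pushforwards $F,F'$ of $L,L'$ to the stable model lie in $J$.
\end{enumerate}
The stack $\FX$ is irreducible, of finite type, and smooth over $\FM_{g,n}$, and it maps to $J\times_BJ$. Let $p\colon\FX_1\to\FX$ be its universal curve. Because of the trivializations, the two pullbacks of $\xi$ to $\FX_1$ are
\[
\xi=c_1(L),\qquad\xi'=c_1(L').
\]

There is a nonsingular quasiprojective variety $X$, with a map to $\FX$, such that $\rho\colon X\to J\times_BJ$ is proper, surjective, and generically finite. To construct it, note that the choices of universal line bundles with the above trivializations form a $\mu_r\times\mu_r$-gerbe over $J\times_BJ$. Take an alteration of this gerbe. It carries two quasistable curves $C',C''$, which agree over the locus of nonsingular curves. After a further alteration, the diagonal map over this locus extends to a stable map $\CC\to C'\times_XC''$. The two projections are birational maps between families of nodal curves of the same genus, so they are contractions. By stability, each unstable component of a fiber of $\CC$ maps onto an unstable component of $C'$ or of $C''$. Hence $\CC$ is semistable and (a)--(c) hold.

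Let $E=Rp_*(L^{-1}\otimes L')$, a perfect complex of rank $1-g$ on $X$.

\begin{prop}\label{prop:chern}
We have $\rho_*c_g(-E)=\deg(\rho)\,[\Delta_{J/B}]$.
\end{prop}

\begin{proof}
Represent $E$ by a map of vector bundles $E^0\to E^1$. Where $H^0(L^{-1}\otimes L')=0$, this map is injective on fibers. Its cokernel is then a vector bundle of rank $g-1$, so $c_g(-E)$ vanishes on this open set.

At any other point there is a nonzero map $L\to L'$. Since $L$ is a quotient of the pullback of $F$, the induced map $F\to F'$ is nonzero. By Lemma~\ref{lem:hom}, the point lies over the diagonal.

So $\rho_*c_g(-E)$ is supported on the diagonal, which is irreducible and has the dimension of this class. The class is therefore a multiple of $[\Delta_{J/B}]$. We find the multiple by pushing forward to the first factor. For a nonsingular curve $C_b$ and a fixed $L$, we have $c(-E)=e^\theta$ in the cohomology of $\Pic^d(C_b)$ \cite[Chapter VII]{ACGH}, and $\int\theta^g/g!=1$.
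\end{proof}

\subsection{Piecewise polynomials}
Let $S$ be of finite type and smooth over some $\FM_{g,N}$. A \emph{piecewise polynomial} $\varphi$ on $S$ assigns to each point a polynomial in the edge lengths of its dual graph. The assignment must be compatible with isomorphisms, and with generization, under which the lengths of the smoothed nodes are set to $0$. There is an associated class $[\varphi]\in\Chow^*(S)$; see \cite{MPS,HMPPS}. We use the following standard properties.

The map $\varphi\mapsto[\varphi]$ is a ring homomorphism compatible with pullbacks, and on $\Mbar_{g,N}$ its values are tautological. On the normalization of a stratum, the length of an edge represents the first Chern class of the corresponding normal line bundle. Pushing forward from this normalization amounts to multiplying by the product of the normal lengths and summing over preimages.

A piecewise polynomial on the universal curve $p\colon S_1\to S$ is a function of a metric dual graph together with a point on it.

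\begin{lem}\label{lem:eval}
Let $\varphi$ be a piecewise polynomial on $S_1$ which is affine along each edge and constant along each leg. For a line bundle $H$ on $S_1$, we have
\[
p_*\big(c_1(H)\cdot[\varphi]\big)=\Big[\sum_v\deg_v(H)\,\varphi(v)\Big],
\]
where $v$ runs over the vertices of the dual graph.
\end{lem}

\begin{proof}
Let $\iota\colon S^{[k]}\to S$ parameterize ordered $k$-tuples of distinct nodes $e_1,\dots,e_k$, and let $\eta_1,\dots,\eta_k$ be its normal classes. Let $\widetilde\CC\to S^{[k]}$ be the partial normalization of the curve at these nodes, with its map $\tilde\iota\colon\widetilde\CC\to S_1$. It is a union of normalized strata of $S_1$.

Let $m\in\BZ_{>0}^k$ and $\ell^m=\prod\ell(e_i)^{m_i}$. Setting the other lengths to $0$, we see that the coefficient of $\ell^m$ in $\varphi(v)$ depends only on the connected component of $\widetilde\CC$ containing $v$. It defines a locally constant function $c_m$ on $\widetilde\CC$. We claim that
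\begin{equation}\label{eq:PP}
[\varphi]=\sum_{k,m}\frac1{k!}\,\tilde\iota_*\Big(c_m\prod_i\eta_i^{m_i-1}\Big).
\end{equation}
The right-hand side is the class of a piecewise polynomial. A tuple $(e_1,\dots,e_k)$ and an exponent $m$ contribute $c_m(v)\ell^m/k!$ at a vertex $v$. This contribution is constant along legs and along edges other than the $e_i$. At a point of $e_i$ at distances $s,s'$ from its ends $v,v'$, it equals
\[
\frac1{k!}\big(c_m(v)\,s'+c_m(v')\,s\big)\,\frac{\ell^m}{\ell(e_i)} .
\]
So this piecewise polynomial is affine on edges, constant on legs, and agrees with $\varphi$ at the vertices. It therefore equals $\varphi$.

Now multiply \eqref{eq:PP} by $c_1(H)$ and push forward through $\widetilde\CC\to S^{[k]}\to S$. This replaces $c_m$ by $\sum_v\deg_v(H)c_m(v)$ and $\tilde\iota$ by $\iota$, which gives the stated class.
\end{proof}

\subsection{The Todd class}
We say that a class on $\FX_k$ has \emph{order} $\leq m$ if it is a linear combination of classes
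\[
f_*(q_N^*\gamma\cdot\mu).
\]
Here $f\colon\FX_N\to\FX_k$ is a forgetful map, $\gamma\in R^*(B_N)$, and $\mu$ is a monomial of degree at most $m$ in the $\xi_i$ and $\xi_i'$. Forgetful pushforwards preserve the order. By the first map in \eqref{eq:bir}, orders add under products.

\begin{lem}\label{lem:normal}
A class of order $\leq m$ on $\FX$ can be written as
\[
\sum_{k+l\leq m}p_{k+l\,*}\big(q_{k+l}^*\gamma_{k,l}\cdot\xi_1\cdots\xi_k\,\xi'_{k+1}\cdots\xi'_{k+l}\big),\qquad\gamma_{k,l}\in R^*(B_{k+l}).
\]
\end{lem}

\begin{proof}
On $\FX_N$, the class $\xi_i$ is the pushforward from $\FX_{N+1}$ of $\xi_{N+1}$ times the divisor of the section $y_i$. This divisor is pulled back from $B_{N+1}$. The same holds for $\xi'_i$. So we may move each factor of $\mu$ to a marking of its own. A marking which carries no factor is then removed by pushing $\gamma$ forward, using the second map in \eqref{eq:bir}.
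\end{proof}

\begin{prop}\label{prop:todd}
For $j\geq1$, the class $\td_j(T_p)\in\Chow^j(\FX_1)$ has order $\leq 2j-2$. It has such an expression which is independent of $J$ and $d$.
\end{prop}

\begin{proof}
The logarithmic relative tangent bundle of $p$ is $\omega_p^{-1}$. The residue sequences for the loci of singular curves in $\FX_1$ and $\FX$ give Mumford's formula in the form
\[
\td(T_p)=\td(\omega_p^{-1})\cdot\Big(1+\sum_{j\geq2}[\nu_j]\Big).
\]
Here $\nu_j$ vanishes on legs. At a point at distances $u_1,u_2$ from the ends of its edge, its value is the degree $j$ part $\tau(u_1,u_2)$ of
\[
\frac{T(u_1)\,T(u_2)}{T(u_1+u_2)},\qquad T(u)=\frac{u}{1-e^{-u}} .
\]
We only use that $\tau$ is symmetric, homogeneous of degree $j$, and divisible by $u_1u_2$. Since $\omega_p$ is pulled back from $B_1$, it suffices to show that $[\nu_j]$ has order $\leq2j-2$.

\smallskip\noindent\emph{Step 1: inclusion--exclusion.}
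Identify an edge of the \emph{stable} metric graph with $[0,\ell]$, and let $s\in[0,\ell]$ be the position of the moving point. By (a) and (b), the semistable graph has at most two vertices inside this edge. They are the point $u_L$ where $L$ has degree $1$ and the point $u_{L'}$ where $L'$ has degree $1$. Either may be absent, and the two may coincide.

Call a subset $I\subset\{L,L'\}$ \emph{present} on the edge if $u_H$ exists for all $H\in I$. In this case let $s_I^-$ and $s_I^+$ be the minimum and the maximum of $s$ and the $u_H$, $H\in I$. Set
\[
D(s^-,s^+)=\tau(s-s^-,s^+-s)-\tau(s-s^-,\ell-s)-\tau(s,s^+-s)+\tau(s,\ell-s).
\]
Then
\begin{equation}\label{eq:incl}
\nu_j=\sum_{I\text{ present}}(-1)^{|I|}D(s_I^-,s_I^+).
\end{equation}
Indeed, the term $I=\emptyset$ is $\tau(s,\ell-s)$. If $s\leq u_L$, the terms $\emptyset$ and $\{L\}$ add up to $\tau(s,u_L-s)$. If moreover $u_L\leq u_{L'}$, the two remaining terms cancel. If $u_L\leq s\leq u_{L'}$, the four terms add up to $\tau(s-u_L,u_{L'}-s)$. The other cases follow by symmetry.

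The term $I=\emptyset$ is pulled back from $B_1$, so it has order $0$. Fix $I\neq\emptyset$. The polynomial $D$ vanishes for $s^-=0$ and for $s^+=\ell$, and it is unchanged when the edge is reversed. Hence the $I$-th term of \eqref{eq:incl} is a linear combination of the functions
\begin{equation}\label{eq:mono}
\sum_{\text{orientations}}s^{i}(\ell-s)^{i'}(s_I^-)^{a}(\ell-s_I^+)^{b},\qquad a,b\geq1,\quad i+i'+a+b=j .
\end{equation}
The sum is over the two orientations of the edge, and the function is zero on legs and on edges where $I$ is not present.

\smallskip\noindent\emph{Step 2: order statistics.}
Set $K=\max(a,b)\leq j-1$ and $N=K|I|\leq2j-2$. We show that \eqref{eq:mono} has order $\leq N$.

Define a piecewise polynomial $\varphi$ on $B_{1+N}$ as follows. The $1+N$ new legs retract to points $s,z_1,\dots,z_N$ of the stable $n$-marked metric graph. Put $\varphi=0$ unless all these points lie in the interior of one edge. If they do, orient the edge and form the list consisting of $z_1,\dots,z_N$ and of $K$ copies of $s$. Sort it as $t_1\leq\dots\leq t_{K+N}$, and put
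\[
\varphi=\sum_{\text{orientations}}s^i(\ell-s)^{i'}\prod_{c=1}^{a}t_c\ \prod_{c=1}^{b}(\ell-t_{K+N+1-c}).
\]
This is a polynomial on each combinatorial type. It is continuous, because $a,b\geq1$ makes it vanish when any of the points reaches an end of the edge. So it is a piecewise polynomial, and $[\varphi]\in R^*(B_{1+N})$.

Since $a+b\leq K+N$, the two products involve distinct entries of the list. Each $z_c$ occurs only once in the list. Hence, as a function of $z_c$, the function $\varphi$ is affine on each segment between the other points.

Pull $\varphi$ back to $\FX_{1+N}$. Assign $K$ of the last $N$ markings to each $H\in I$, and multiply $[\varphi]$ by $c_1(H)$ at each marking assigned to $H$. Now forget these $N$ markings one at a time. By the previous paragraph, Lemma~\ref{lem:eval} applies at each step. It replaces $z_c$ by a sum over the vertices of the semistable graph, weighted by the degree of $H$; the vertices created by new markings have degree $0$. The stable vertices contribute $0$. So $z_c$ is replaced by $u_H$, and the result is $0$ if $u_H$ is absent. The resulting function is still affine in each remaining $z_{c'}$ between the vertices and the other points, so the process can continue.

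At the end, $s$ and each $u_H$, $H\in I$, occur $K$ times in the list. Its first $K$ entries then equal $s_I^-$, and its last $K$ entries equal $s_I^+$. The result is \eqref{eq:mono}, and we have used $N$ factors $\xi_c$ or $\xi'_c$. None of the functions $\varphi$ depends on $J$ or $d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:diag}}
By Grothendieck--Riemann--Roch, $\ch_j(E)$ is the pullback to $X$ of
\[
\sum_{i=0}^{j+1}\frac1{i!}\,p_*\big((\xi'-\xi)^i\,\td_{j+1-i}(T_p)\big)\in\Chow^j(\FX).
\]
Let $j\geq1$. The term $i=j+1$ has order $\leq j+1\leq2j$. By Proposition~\ref{prop:todd}, a term with $i\leq j$ has order $\leq i+2(j-i)\leq 2j$. The class $c_g(-E)$ is a universal polynomial of weight $g$ in $\ch_1(E),\dots,\ch_g(E)$. So it is the pullback of a class of order $\leq2g$. By Lemma~\ref{lem:normal},
\[
c_g(-E)=\sum_{k+l\leq2g}p_{k+l\,*}\big(q_{k+l}^*\gamma_{k,l}\cdot\xi_1\cdots\xi_k\,\xi'_{k+1}\cdots\xi'_{k+l}\cap[X_{k+l}]\big),
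\]
where the $\gamma_{k,l}\in R^g(B_{k+l})$ are independent of $J$ and $d$.

Now consider
\[
Y=J_k\times_{B_k}B_{k+l}\times_{B_l}J_l .
\]
The maps $q_k,q_l$ are flat by Lemma~\ref{lem:Jk}. Hence $Y$ is integral, and $\Phi_k\circ\gamma_{k,l}\circ\Psi_l$ is the pushforward to $J\times_BJ$ of $\gamma_{k,l}\cdot\xi_1\cdots\xi_k\,\xi'_{k+1}\cdots\xi'_{k+l}\cap[Y]$. The natural map $X_{k+l}\to Y$ is proper and generically finite of degree $\deg(\rho)$. So $\rho_*$ takes the $(k,l)$-th term above to $\deg(\rho)\,\Phi_k\circ\gamma_{k,l}\circ\Psi_l$. Proposition~\ref{prop:chern} completes the proof. \qed

\section{The intrinsic ring}

We now combine the two bounds to prove Theorems~\ref{thm:main} and~\ref{thm:indep}. For $0\leq k\leq2g$, set
\[
\Lambda_k:=\sum_{l\leq2g-k}\gamma_{k,l}\circ\Psi_l .
\]
Both $\Phi_k$ and $\Lambda_k$ are correspondences of degree $0$. Theorem~\ref{thm:diag} and \eqref{eq:orth} give
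\begin{equation}\label{eq:key}
\sum_{k=0}^{2g}\Phi_k\circ\Lambda_k=\id,\qquad
\Lambda_k\circ\Phi_m=0\quad(m<k),\qquad
\Lambda_m\circ\Phi_m=(-1)^g\gamma_{m,2g-m}\circ\sW_m .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}(i, ii)}
The filtration is multiplicative by Lemma~\ref{lem:formal}. The first identity in \eqref{eq:key} gives $\sC_{2g}\sA^*(J)=\sA^*(J)$. Hence the $\Phi_k$ induce a surjective homomorphism of bigraded $\sA^*(B)$-algebras
\[
\Big(\bigoplus_{k\geq0}\sA^*(B_k),\star\Big)\to\Gr^{\sC}_\bullet\sA^*(J),
\]
which is zero for $k>2g$. It remains to compute its kernel for $m\leq2g$.

If $\Phi_m(\alpha)\in\sC_{m-1}\sA^*(J)$, then \eqref{eq:orth} gives $\sW_m(\alpha)=(-1)^g\Psi_{2g-m}\Phi_m(\alpha)=0$. Conversely, if $\sW_m(\alpha)=0$, then \eqref{eq:key} gives
\[
\Phi_m(\alpha)=\sum_{k<m}\Phi_k\big(\Lambda_k\Phi_m(\alpha)\big)\in\sC_{m-1}\sA^*(J).
\]
So the kernel is $\ker\sW_m$. \qed

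\subsection{Motives}
Let $J'$ be a second fine compactified Jacobian over $B$, with correspondences $\Phi'_k,\Lambda'_k$. Set
\[
T:=\sum_{k=0}^{2g}\Phi'_k\circ\Lambda_k\colon h(J/B)\to h(J'/B).
\]

\begin{prop}\label{prop:motive}
The morphism $T$ is an isomorphism of relative Chow motives. It respects the Chern filtrations, and $T\Phi_m(\alpha)\equiv\Phi'_m(\alpha)$ modulo $\sC_{m-1}\sA^*(J')$.
\end{prop}

\begin{proof}
By \eqref{eq:key}, we have $\Lambda_m\circ\Phi_m=\Lambda'_m\circ\Phi'_m$. Therefore, for $m\leq2g$,
\begin{equation}\label{eq:T}
T\circ\Phi_m-\Phi'_m=\sum_{k<m}\Phi'_k\circ(\Lambda_k\circ\Phi_m-\Lambda'_k\circ\Phi'_m).
\end{equation}
This gives the second statement. Define $T'$ by exchanging $J$ and $J'$, and put $U=T'\circ T-\id$. Applying \eqref{eq:T} twice shows that $U\circ\Phi_m$ is a sum of correspondences of the form $\Phi_k\circ(\cdots)$ with $k<m$. By induction $U^{m+1}\circ\Phi_m=0$, so $U^{2g+1}=0$ by \eqref{eq:key}. Thus $T'\circ T$ is invertible, and by symmetry so is $T\circ T'$.
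\end{proof}

\begin{cor}\label{cor:support}
Every simple summand of $R\pi_*\BQ_J$ has support $B$.
\end{cor}

\begin{proof}
For a classical fine compactified Jacobian $J'$, this is the support theorem of \cite{MSV}, which is local on $B$; see also \cite[Section 2.4]{BMSY}. Such a $J'$ exists, and the realization of $T$ identifies the two direct images.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(iii)}\label{sec:PC}
Set $\mathfrak p_m=\sum_{k\leq m}\Phi_k\circ\Lambda_k$. By \eqref{eq:key}, we have $\mathfrak p_m\circ\Phi_k=\Phi_k$ for $k\leq m$. Hence $\mathfrak p_m$ is an idempotent. On global cohomology and on stalks, its image is the sum of the images of $\Phi_0,\dots,\Phi_m$. It splits the direct image as
\[
R\pi_*\BQ_J=\im(\mathfrak p_m)\oplus\im(\id-\mathfrak p_m).
\]

We compute the stalks at a nonsingular curve $C_b$. The normalization of $\xi$ kills its K\"unneth component in $H^2(J_b)$. So on $C_b\times J_b$ we have
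\[
\xi=d\,[\mathrm{pt}]+\zeta,
\]
where $\zeta\in H^1(C_b)\otimes H^1(J_b)$ gives the standard isomorphism $H^1(C_b)\simeq H^1(J_b)$. Thus $\Phi_k$ takes values in $H^{\leq k}(J_b)$. In degree $k$ it is, up to a sign depending only on $k$, the composition of the surjections
\begin{equation}\label{eq:stalk}
H^k(B_{k,b})\to H^k(C_b^k)\to H^1(C_b)^{\otimes k}\to\textstyle\bigwedge^kH^1(C_b)=H^k(J_b).
\end{equation}
Here the first map is the pushforward along the birational map $B_{k,b}\to C_b^k$.

So the generic stalks of the two summands are $H^{\leq m}(J_b)$ and $H^{>m}(J_b)$. By the decomposition theorem and Corollary~\ref{cor:support}, both summands are sums of shifted simple perverse sheaves with support $B$. Their perverse degrees can therefore be read off from the generic stalks. Hence $\im(\mathfrak p_m)\to R\pi_*\BQ_J$ is the perverse truncation ${}^{\mathfrak p}\tau_{\leq m+\dim B}$. Taking global cohomology gives $\sC_mH^*(J)=P_mH^*(J)$. \qed

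\subsection{Proof of Theorem \ref{thm:indep}}
Theorem~\ref{thm:main} provides the two ring isomorphisms. By Proposition~\ref{prop:motive}, they are induced by $T$. It remains to compare with \cite{BMSY}.

Let $\mathbb V$ be the local system with fibers $H^1(C_b)$ on the locus of nonsingular curves. By Corollary~\ref{cor:support}, the perverse cohomology sheaves of both direct images are the intermediate extensions of the $\bigwedge^k\mathbb V$. A morphism between these is determined by its restriction to this locus.

The surjection \eqref{eq:stalk} is the same for $J$ and $J'$. By \eqref{eq:T}, the morphism $T$ therefore induces the identity of $\bigwedge^k\mathbb V$. The isomorphism of \cite[Sections 2.3 and 2.4]{BMSY} is also induced by morphisms of perverse cohomology sheaves. It is obtained by translating to degree $0$, and composing one graded Fourier transform with the inverse of another. Translations act trivially on $\bigwedge^k\mathbb V$, and the two Fourier transforms coincide over nonsingular curves. So it too induces the identity of $\bigwedge^k\mathbb V$, and the two isomorphisms agree. \qed

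\begin{rmk}\label{rmk:IH}
The proof identifies the cohomological ring $\mathbb A_B$ with $\bigoplus_kIH^{*-k}(B,\bigwedge^k\mathbb V)$, independently of $J$. By Wu's support theorem \cite{Wu}, this space is also $\Gr^P_\bullet IH^*$ of the good moduli space attached to a degenerate polarization. The latter therefore inherits a canonical ring structure, as asked in \cite[Question A]{Wu}. This is a transport of structure; we do not construct the product on the singular space directly.
\end{rmk}

\section{Tautological rings}\label{sec:taut}

In this section we take $B=\Mbar_{g,n}$ and prove Theorem~\ref{thm:taut}.

\subsection{Tautological classes}
The tautological ring $R^*(J)\subset\Chow^*(J)$ is spanned by the decorated strata classes \cite{BHPSS,BMP}. Such a class is indexed by a quasistable graph with a multidegree. The decoration is a monomial in the classes $\psi$ and $\xi$ at legs and half-edges, and in the classes
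\[
\kappa_{a,b}[v]=p_{v*}\big(c_1(\omega)^a\,\xi^b\big),
\]
where $p_v$ is the curve at the vertex $v$. If $n\geq1$ and $L$ is trivialized along $x_1$, as in \cite{BMSY}, then $c_1(L)$ and $\xi$ differ by a tautological divisor, so one gets the same ring. The tautological ring in cohomology is the image of $R^*(J)$.

By the usual calculus of decorated strata \cite{Ba,BS}, these classes are preserved by products, by pullback along stabilization maps, and by pushforward along forgetful maps. Hence
\begin{equation}\label{eq:taut1}
\Phi_k\big(R^*(B_k)\big)\subset R^*(J).
\end{equation}
We need the corresponding statement for $\Psi_k$.

\subsection{Pushforwards}
For classical $J$, the following lemma is contained in \cite{AP,HMPPS}. We check that the construction needs only properness and (F2).

\begin{lem}\label{lem:AJ}
Let $J$ be a fine compactified Jacobian of degree $d$ over $\Mbar_{g,N}$, and let $M$ be a line bundle of degree $d$ on the universal curve. The rational section of $J$ defined by $M$ becomes a morphism on a nonsingular toroidal modification $S\to\Mbar_{g,N}$.
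\end{lem}

\begin{proof}
For each stable graph $\Gamma$, consider triples $(\Gamma',\delta,w)$ of the following kind. The pair $(\Gamma',\delta)$ consists of the subdivision of $\Gamma$ and the multidegree given by some point of $J$. The flow $w$ on $\Gamma'$ is integral, has no oriented cycles, and has divergence $\delta-\underline{\deg}\,M$. There are finitely many triples.

The positive edge lengths on $\Gamma'$ for which $w$ is the slope of a function form a relatively open rational cone. This cone embeds in the cone of edge lengths of $\Gamma$, with inverse given by integral linear forms. Indeed, the slopes on the two halves of a subdivided edge differ by $1$. Since the sheaf is simple, this edge lies on a cycle containing no other subdivided edge, and the equation of this cycle determines the lengths of the two halves.

Choose $S$ so that each of these cones is a union of relatively open cones of $S$. Given $s\in S$, take a trait through $s$ whose generic curve is nonsingular. By properness, $M$ has a limit in $J$. This limit is the twist of $M$ by a vertical Cartier divisor on a quasistable model. So the vector of thicknesses of the nodes lies in the cone of a triple $(\Gamma',\delta,w)$, where $(\Gamma',\delta)$ is the type of the limit. The whole relatively open cone of $s$ then lies in this cone.

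On an \'etale neighborhood of $s$, the triple therefore defines a quasistable curve and a twist of $M$, of type $(\Gamma',\delta)$ at $s$. By (F2), this twist lies in $J$ at $s$, and hence near $s$. It extends the rational section.
\end{proof}

\begin{prop}\label{prop:taut}
We have $\Psi_l\big(R^*(J)\big)\subset R^*(B_l)$ for all $l$.
\end{prop}

\begin{proof}
We first observe that every decorated stratum class is a linear combination of classes
\begin{equation}\label{eq:form}
p_{k*}\big([\varphi]\cdot q_k^*\alpha\cdot\mu\big),\qquad k\geq1,
\end{equation}
where $\varphi$ is a piecewise polynomial on $J_k$, $\alpha\in R^*(B_k)$, and $\mu$ is a monomial in the $\xi_i$.

To see this, insert in each edge and each leg a vertex of genus $0$ and degree $0$ carrying a new marking. This does not change the normalized stratum. The classes $-\psi$ become normal classes, and the classes $\xi$ become the $\xi_i$ at the new markings. Next, for each factor $\kappa_{a,b}[v]$, add a marking at $v$ and decorate it with $c_1(\omega)^a\xi^b$. The resulting stratum of $J_k$ maps birationally onto the fiber product of the corresponding curves $p_v$. Its class, multiplied by the pulled-back normal classes, is the class of a piecewise polynomial. This gives \eqref{eq:form}. If no marking was added, we add one decorated with $c_1(\omega)/r$.

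By \eqref{eq:bir} and the projection formula, it now suffices to show that
\[
q_{m*}([\varphi]\cdot\mu)\in R^*(B_m)
\]
for $m\geq1$ and all $\varphi,\mu$ on $J_m$. Apply Lemma~\ref{lem:AJ} to $J_{m+g}\to B_{m+g}$ and the line bundle
\[
\CO\big(y_{m+1}+\dots+y_{m+g}+(d-g)y_1\big).
\]
Composing with $J_{m+g}\to J_m$, we get a toroidal modification $\epsilon\colon S\to B_{m+g}$ and a morphism $f\colon S\to J_m$ over $B_m$. By Jacobi inversion, $f$ is generically finite of degree $g!$. Hence
\[
g!\cdot q_{m*}([\varphi]\cdot\mu)=\pr_{1*}\,\epsilon_*f^*([\varphi]\cdot\mu).
\]

The preimage under $f$ of the boundary of $J_m$ is the boundary of $S$. So $f^*[\varphi]$ is the class of a piecewise polynomial on $S$. Each $f^*\xi_i$ is a tautological divisor over $\mathcal M_{g,n+m+g}$, so on $S$ it is the pullback of a tautological divisor plus a boundary divisor. Thus $f^*([\varphi]\cdot\mu)$ is a sum of classes $\epsilon^*\beta\cdot[\varphi']$ with $\beta$ tautological. Finally, $\epsilon_*$ takes classes of piecewise polynomials to tautological classes \cite{MPS}.
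\end{proof}

\subsection{Proof of Theorem \ref{thm:taut}}
The argument is the same in Chow and in cohomology. Let $z\in R^*(J)\cap\sC_m\sA^*(J)$. By \eqref{eq:key},
\[
z=\sum_{k\leq m}\Phi_k(\Lambda_kz).
\]
Each $\Lambda_kz$ is tautological, by Proposition~\ref{prop:taut} and because the $\gamma_{k,l}$ are tautological. Together with \eqref{eq:taut1}, this gives
\[
R^*(J)\cap\sC_m\sA^*(J)=\sum_{k\leq m}\Phi_k\big(R^*(B_k)\big).
\]
Hence $\Gr^{\sC}_mR^*(J)$ is the image of $R^*(B_m)$ in $\Gr^{\sC}_m\sA^*(J)\simeq\sA^*(B_m)/\ker\sW_m$. \qed

\end{document}
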